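# JONSSON ALGEBRAS AND THE DEGREE OF MAHLONESS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah proved that an inaccessible Jonsson cardinal λ is λ×ω-Mahlo. We raise λ×ω to λ⁺ when the cardinals in some club of λ are not Jonsson and satisfy a weak form of GCH. For example, under GCH the first Jonsson cardinal, if regular, is greatly Mahlo. We also prove, relative to a measurable limit of measurables, that λ×ω is the exact bound in ZFC alone: the first strongly inaccessible λ which is λ×ω-Mahlo can be Jonsson.

## Annotated Content

**§1 Jonsson algebras below the greatly Mahlo**

[We state the two theorems and prove the first, by comparing one collapsed Jonsson model with many later ones.]

**§2 Ranked clubs over one ladder system**

[We force λ⁺ arbitrarily sparse clubs, each with a rank function bounding the Mahlo degree. The main point is 2.6, which gives strategic closure even when many threads are added.]

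**§3 A Jonsson cardinal of degree λ×ω**

[We end-extend a small model while continuing many threads at once (3.4), and repeat this λ times along a ranked club (3.6).]

Sections 2 and 3 do not use the proof in §1.

## §1 Jonsson algebras below the greatly Mahlo

"Inaccessible" means weakly inaccessible. Let acc(e) = {δ>0 : δ = sup(e∩δ)}. In forcing, q ≤ p means that q is stronger.

For inaccessible λ let A_0 = λ and

A_{γ+1} = {δ<λ : cf(δ)>ω and A_γ∩δ is stationary in δ}.

At limit γ<λ⁺ take intersections or diagonal intersections. Let rk(λ) be the least γ with A_γ nonstationary, or λ⁺ if there is none. For λ×ω ≤ γ ≤ λ⁺, λ is γ-Mahlo iff rk(λ) ≥ γ, as in [Ah]. Greatly Mahlo means λ⁺-Mahlo.

Tryba and Woodin showed that every stationary subset of a regular Jonsson cardinal reflects. After [Sh:365] and [Sh:380], Shelah obtained the following, which we shall use.

> **[Sh:413, 1.1].** If λ is inaccessible and rk(λ) < λ×ω, then λ carries a Jonsson algebra.

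He asked whether the first λ which is λ×ω-Mahlo can be Jonsson ([Sh:413, end of §1], [Sh:666, §8]). Ahmed [Ah] gave another proof of this bound and asked whether it can be improved. I know of no later improvement.

**1.1 Theorem.** Let λ be inaccessible and not greatly Mahlo. Assume that for some club E of λ:

- (a) no member of E is a Jonsson cardinal;
- (b) 2^δ < δ^{+δ} for every inaccessible δ∈E.

Then λ carries a Jonsson algebra.

The first Jonsson cardinal is not a successor. So under GCH it is singular or greatly Mahlo. The next theorem shows that some additional hypothesis is needed to gain even one step beyond λ×ω.

**1.2 Theorem.** Let λ be a measurable limit of measurable cardinals. In some forcing extension:

- (a) λ is strongly inaccessible and Jonsson;
- (b) rk(λ) = λ×ω;
- (c) rk(β) < β×ω for every strongly inaccessible β<λ.

This answers Shelah's question when "first" is taken among the strongly inaccessible cardinals; see 3.7. The proof is in §§2–3.

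*Proof of 1.1.* Suppose λ is Jonsson. By Shelah's theorem it is Mahlo. We may assume that E consists of limit cardinals. Fix a large regular χ. Call M ≺ (H(χ),∈) *large* if λ,E∈M, |M| = |M∩λ| = λ and λ ⊄ M. Every member of H(χ) belongs to a large model.

For large M put β_M(δ) = min(M∩λ∖δ), and

Γ⁰(M) = {α∈E : α is inaccessible, otp(M∩α) = α, α ⊄ M}, Γ(M) = λ∩acc(Γ⁰(M)).

Then Γ(M) is a club. The first two facts use standard arguments from [Sh:365]; see also [Ah, §2]. By elementarity:

(∗)₁ If δ = sup(M∩δ) < β_M(δ), then δ∈acc(e) for every club e∈M of β_M(δ). Also δ and β_M(δ) lie in every club of λ belonging to M.

(∗)₂ If δ∈Γ(M), then β_M(δ) is inaccessible and greater than δ. Moreover, any fewer than λ members of H(χ) belong to a single large model.

[Why? No δ∈Γ⁰(M)∪Γ(M) belongs to M, since a Jonsson algebra on δ in M would give δ ⊆ M. For α∈Γ⁰(M) the ordinal β_M(α) is regular. Otherwise its cofinality is less than α, and (∗)₁ makes α singular.

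For an infinite cardinal μ∈M∩λ let M[μ] = {f(x) : f∈M, x<μ} ≺ H(χ). If μ<α∈Γ⁰(M) and f∈M, then sup(f[μ]∩β_M(α)) lies in M∩β_M(α) ⊆ α. So α∉M[μ] and M[μ] is large. This gives the second assertion.

If β_M(δ) were singular, of cofinality μ, then μ<δ, and δ∈M[μ] by (∗)₁. A Jonsson algebra on δ would give δ ⊆ M[μ]. But Γ⁰(M) meets (μ,δ). Finally, β_M(δ)∈E is a limit cardinal.]

(∗)₃ There are g : λ → Ord, a club E₀ ⊆ E and a function o on E₀ with o(β)∈g[β], such that every regular β∈λ∩acc(E₀) has a club e_β ⊆ E₀∩β on which o < o(β).

[Why? Let γ = rk(λ) and let g map λ onto γ+1. For a club of β, the least ν∈g[β] with β∉A_ν exists and is a successor ν′+1. Call it o(β). If β is a regular limit point of this club, then A_{ν′}∩β is nonstationary. So club many α<β satisfy ν′∈g[α] and α∉A_{ν′}.]

Fix a large M containing these objects. Let N be its transitive collapse and let Γ = Γ(M). From now on g, E₀, o and ⟨e_β⟩ denote their images in N. For δ∈Γ the collapse sends β_M(δ) to δ. Hence δ∈acc(E₀), and N satisfies "δ is inaccessible and 2^δ = δ^{+ζ}" for some ζ<δ.

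By Fodor's lemma, ζ is constant on a stationary S ⊆ Γ. Only |ζ|+1 cardinals of N then lie in [δ,(2^δ)^N], and ℵ_{|ζ+ω|⁺} < λ. So, shrinking S, we can fix a regular uncountable θ<λ such that

(∗)₄ for δ∈S, no cardinal of N in [δ,(2^δ)^N] has true cofinality θ.

Choose large models M_i, for i<θ, containing N, Γ, g, o, ⟨e_β⟩ and every Γ_l = Γ(M_l) with l<i. The clubs Γ_i decrease and are included in Γ. Let Γ* be their intersection.

(∗)₅ An ordinal γ∈[min Γ*, λ) belongs to only finitely many M_i.

[Why? Put x_i = max(Γ_i∩(γ+1)). If l<i and γ∈M_i, then x_l∈M_i. Thus x_l∉Γ_i, and x_i < x_l.]

Choose δ∈S∩Γ* such that, whenever x<δ and {α : o(α) = g(x)} is stationary, this set meets Γ* unboundedly below δ. Let β_i = β_{M_i}(δ). Since β_i∈Γ, the club e_{β_i} is defined and belongs to N∩M_i. So C_i = e_{β_i}∩δ is a club of δ belonging to N.

Take 𝓑∈N of least N-cardinality μ such that Z = {i<θ : C_i∈𝓑} has size θ. If μ is infinite then cf(μ) = θ, since otherwise a proper initial segment of an enumeration of 𝓑 in N would do. By (∗)₄, μ<δ.

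As Z is uncountable, there is i*∈Z such that Z′ = {i∈Z : o(β_i) ≤ o(β_{i*})} is infinite. By elementarity, o(β_{i*}) = g(x) for some x∈M_{i*}∩β_{i*} ⊆ δ. The set {α : o(α) = g(x)} belongs to M_{i*} and contains β_{i*}, so it is stationary by (∗)₁. Hence there is α∈Γ*∩(μ,δ) with o(α) = o(β_{i*}).

For i∈Z′ we have α∉C_i. Since M_i∩α is unbounded in α, the ordinal η_i = min(e_{β_i}∖α) belongs to M_i. So does γ_i = max(Γ∩(η_i+1)), which is at least α. By (∗)₅, some sequence γ_{i_0}, γ_{i_1}, … is strictly increasing. Its supremum γ belongs to Γ and is also the supremum of the η_{i_n}. But these all lie in

{min(b∖α) : b∈𝓑, b ⊆ δ, b ⊄ α},

a set in N of N-cardinality at most μ<γ. Thus γ is singular in N, a contradiction. □₁.₁

## §2 Ranked clubs over one ladder system

**2.1 Definition.**

1) A *label* is a pair ν = (n,η)∈ω×Ord, and lev(ν) = n. Labels are ordered lexicographically. For m<ω let ν+m = (n+m,η).

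2) A *ladder system* L assigns to each δ of cofinality ω in its domain a cofinal set L_δ ⊆ δ of order type ω. A set e is *coherent* if L_δ∖e is finite for every δ∈acc(e) of cofinality ω.

3) A *ranked set* over L is a closed set u with a labelling ρ such that, for each δ∈u∩acc(u):

- (R1) some coherent club e ⊆ u∩δ of δ, called a *witness*, satisfies ρ(x)<ρ(δ) for all x∈e;
- (R2) ρ(δ) = (n,η), where η ≤ 2^{|u∩x|} for some x<δ.

4) A *pattern* on θ is a ladder system on θ+1 with a labelling making θ+1 a ranked set. We always give nonlimit ordinals the label (0,0) in a pattern.

**2.2 Observation.**

1) Let β be strongly inaccessible. If β has a ranked club, then rk(β) ≤ β×ω. If β has a pattern, then rk(β) < β×ω.

2) Collapsing a ranked set with a last element gives a pattern.

3) If every strongly inaccessible β ≤ θ has a pattern, then so does θ.

*Proof.* 1) By induction on (n,η)∈ω×β, the set {δ∈u : ρ(δ)<(n,η)}∩A_{β×n+η} is nonstationary. Successor steps use (R1), and limit η uses completeness of the nonstationary ideal. At (n+1,0) use normality: by (R2), the second component of ρ(δ) is below δ for strong limit δ∈acc(u). Both assertions follow, the second by using a witness at β.

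2) Use the images of the sets L_δ∩u as ladders.

3) Induct on θ. The case θ ≤ ω is trivial, and the strongly inaccessible case is assumed.

If θ>ω is not a strong limit cardinal, take a pattern on the last strong limit cardinal θ′<θ. Give each limit ξ∈(θ′,θ] any ladder, the label (0,ξ) and the witness (θ′,ξ).

If θ is a singular strong limit, take an increasing continuous ⟨θ_ζ : ζ ≤ cf θ⟩ from above cf θ up to θ. Use a pattern on θ_0, and on (θ_ζ,θ_{ζ+1}] use the tail of a pattern on θ_{ζ+1}. For limit ζ give θ_ζ the label (0,ζ). Its witness is the closure in θ_ζ of {θ_ε+1 : ε<ζ}, and its ladder is chosen inside this set. □₂.₂

The next function is a variant of Todorčević's ρ₂ [To], adjusted to satisfy a triangle inequality.

**2.3 Claim.** Let ⟨C_τ⟩ be a □_λ-sequence with 0∈C_τ. There is c : [λ⁺]² → ω∖{0} such that:

- (a) c(k,τ) ≤ c(k,σ)+c(σ,τ) for k<σ<τ;
- (b) c(k,τ+1) = c(k,τ) for k<τ;
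- (c) c(k,τ) > c(k, min(C_τ∖(k+1))) for k<τ with τ limit.

*Proof.* Define c(·,τ) by recursion, maintaining that c(·,τ)↾σ − c(·,σ) is bounded for each σ<τ. At successors use (b) and c(τ,τ+1) = 1.

For limit τ enumerate C_τ increasingly as ⟨τ_ξ⟩. For k∈[τ_ξ,τ_{ξ+1}) put c(k,τ) = c(k,τ_{ξ+1})+n_ξ, where n_ξ ≥ 1 is least such that

c(l,τ) ≤ c(l,τ_{ξ+1})+n_ξ for all l<τ_ξ.

This number exists because c(·,τ)↾τ_ξ is at bounded distance from c(·,τ_ξ). For successor ξ this follows inductively. For limit ξ the two functions are equal, as C_{τ_ξ} = C_τ∩τ_ξ.

Finally, for k<σ∈[τ_ξ,τ_{ξ+1}),

c(k,τ) ≤ c(k,τ_{ξ+1})+n_ξ ≤ c(k,σ)+c(σ,τ_{ξ+1})+n_ξ = c(k,σ)+c(σ,τ). □₂.₃

∗ ∗ ∗

For the rest of this section λ is strongly inaccessible, every θ<λ has a pattern, and c is as in 2.3. Let Λ = ω×λ. For each 0<σ<λ⁺ fix a surjection λ → σ, and let σ[x] be the image of the set x under it. Put 0[x] = ∅.

**2.4 Definition.** We define Q_σ for σ ≤ λ⁺, given Q_k-names ḣ_k (k<σ) for functions from λ to λ. A condition q consists of a height ht(q)<λ, a ladder system on ht(q)+1, a support supp(q)∈[σ]^{<λ}, and pairs (u_k,ρ_k) for k∈supp(q), such that:

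- (Q1) (u_k,ρ_k) is a nonempty ranked subset of ht(q)+1 with labels in Λ;
- (Q2) if x<x′ are consecutive in u_k, then either q↾k forces ḣ_k(x)<x′, or x∈acc(u_k) and ρ_k(x) ≤ ρ_k(x′);
- (Q3) if x∈u_k and l∈k[x], then l∈supp(q), x∈u_l and lev ρ_l(x) ≤ lev ρ_k(x)+c(l,k).

Here q↾k keeps the ladder system and the coordinates below k. A stronger condition may enlarge the support, and end-extends all components.

Any extension of q↾k in Q_k can be joined to the remaining coordinates of q. We call this *extending q below k*. In particular Q_k is a complete suborder of Q_σ. Also |Q_σ| = λ for σ<λ⁺. By the Δ-system lemma Q_{λ⁺} is λ⁺-c.c., since two conditions with the same ladder system which agree on their common coordinates are compatible.

**2.5 Construction.** Call m : τ → ω *admissible* if m(l) ≤ m(k)+c(l,k) for l<k<τ. Say that q is *(m,ν)-ready* if for each k∈supp(q)∩τ, writing y = max u_k, either

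- q↾k decides ḣ_k(y), or
- y∈acc(u_k) and ρ_k(y) ≤ ν+m(k).

Readiness at k survives extending q below k, and increasing m or ν.

(A) *Adding a point.* Let m be admissible, let q be (m,ν)-ready, and let x<λ be large enough. Enlarge supp(q)∩τ to a set Z∈[τ]^{<λ} which includes τ[x], and includes k[x] for each k∈Z. For each k∈Z add x to u_k with label ν+m(k). Extend the ladder system arbitrarily to height x. This is a condition: readiness gives (Q2), and admissibility gives (Q3).

(B) *Runs.* Suppose we are given:

- an infinite θ<λ, with a ladder system ℓ and a labelling ρ* on θ+1 satisfying (R1), all second components being at most 2^{|θ|};
- a nondecreasing continuous sequence ⟨τ_ζ : ζ ≤ θ⟩;
- an admissible m on τ_θ.

A *run* is a decreasing sequence ⟨q_ζ : ζ ≤ θ⟩, with heights x_ζ, built as follows.

At nonlimit ζ, extend the current condition below τ_ζ to an (m↾τ_ζ, ρ*(ζ))-ready one, and apply (A).

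At limit ζ, take the union and put x_ζ = sup_{ε<ζ} x_ε. If cf ζ = ω, let L_{x_ζ} = {x_ε : ε∈ℓ_ζ}. For each k<τ_ζ in the support, add x_ζ to u_k with label ρ*(ζ)+m(k).

The limit step gives a condition provided (R2) holds at x_ζ. Indeed, each such u_k contains a tail of the x_ε, with labels ρ*(ε)+m(k). So a tail of the image of a witness for ζ is a witness for x_ζ. Clause (Q3) follows from admissibility and k[x_ζ] = ⋃_{ε<ζ} k[x_ε]. Note that (R2) is automatic at k if |u_k| ≥ |θ| was reached before step ζ.

A run is *plain* if ρ*(ζ) = (0,ζ). In that case ℓ is arbitrary.

Call q *μ-long* if |u_k| ≥ μ for all k∈supp(q).

**2.6 Claim.** For σ<λ⁺ and every infinite cardinal μ<λ, the μ-long, (c(·,σ),(0,0))-ready conditions are dense in Q_σ.

*Proof.* Induct on σ, for all μ. The case σ = 0 is trivial.

*Case 1: σ = k+1.* If k is not in the support, use the induction hypothesis and 2.3(b).

Otherwise make a run along a pattern on μ, with τ_ζ = σ, m↾k = c(·,k) and m(k) = 0. At nonlimit steps first decide ḣ_k(max u_k), and then apply the induction hypothesis below k. Clause (R2) holds below k by μ-longness. It holds at k because it holds in the pattern, and u_k contains every x_ε.

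Now |u_k| ≥ μ. Decide ḣ_k(max u_k) and apply the induction hypothesis once more.

*Case 2: σ is a limit.* Enumerate C_σ∪{σ} as ⟨τ_ξ : ξ ≤ ξ*⟩, so ξ* ≤ λ. Let m = c(·,σ)−1, which is admissible. We prove by induction on ξ ≤ ξ*, ξ<λ:

(⊗)_ξ For every μ, the μ-long, (m↾τ_ξ,(0,ξ))-ready conditions are dense in Q_{τ_ξ}.

For ξ = 0 this is trivial. For ξ+1, first apply the outer induction hypothesis to τ_{ξ+1}. By 2.3(c) this takes care of the coordinates in [τ_ξ,τ_{ξ+1}). Then apply (⊗)_ξ below τ_ξ.

For limit ξ we may assume μ ≥ |ξ|. Make a plain run along ⟨τ_ζ : ζ ≤ ξ⟩, using (⊗)_ζ at nonlimit ζ. In the final condition each u_k has size at least μ and ends in an accumulation point labelled (0,ξ)+m(k). This proves (⊗)_ξ.

Every condition of Q_σ lies in some Q_{τ_ξ} with ξ<λ. Since (0,ξ)+m(k) < (c(k,σ),0), we are done. □₂.₆

**2.7 Definition.** Work in the extension by Q_σ, where σ<λ⁺, with generic objects L, u_k, ρ_k. For (1,0) ≤ ν∈Λ put

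S_ν = {x<λ : for all k∈σ[x], x∈u_k and ρ_k(x) < ν+c(k,σ)}.

A condition in B_ν is a function p whose domain is a subset of λ×{ν′∈Λ : ν′ ≥ ν} of size less than λ. Each value p(ζ,ν′), called a *thread*, is a nonempty closed bounded coherent subset of S_{ν′}. A stronger condition may enlarge the domain, and end-extends the threads.

We say that members of B_ν have *type* ν. Let B = B_{(1,0)}. Let B_ν^κ be the product of κ copies of B_ν with supports of size less than λ. It is λ⁺-c.c.

Below, "<λ-strategically closed" means that for each θ<λ the player who moves at limit stages can keep the descending game going for θ+1 moves. Making a forcing closed by pairing a generic structure with its threads is Kunen's method [Ku].

**2.8 Claim.** Let σ<λ⁺.

1) Q_σ and Q_σ∗B_ν^κ are <λ-strategically closed. Hence Q_{λ⁺} adds no sequences of ordinals of length less than λ.

2) Each generic u_k is a ranked club of λ, and each generic thread is a club of λ.

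3) If σ,κ ≥ 1, then Q_σ∗B_ν^κ forces |κ| ≤ 2^λ and adds a pattern on λ.

*Proof.* 1) The player follows a plain run with τ_ζ = σ and m = c(·,σ), applying 2.6 after each move of the opponent. This handles Q_σ. So in the two-step forcing we may assume that second coordinates are ground model objects.

There she also appends x_ζ to every thread present, choosing it above them at nonlimit steps. This is allowed because q_ζ forces x_ζ∈S_{(1,0)}. At limits each thread contains a tail of the x_ε, so it stays coherent. The assertion about Q_{λ⁺} follows from the chain condition.

2) Use the same one-step extensions.

3) Distinct coordinates give distinct threads. Add λ to u_0 with label ν+c(0,σ). A tail of a generic thread through S_ν is a witness. Now apply 2.2(2). □₂.₈

**2.9 Definition.** Let M be an elementary submodel of a large H(χ) containing ⟨B_ν⟩.

1) A condition p in a poset from M is *M-complete* if for each dense D∈M it extends a member of D∩M.

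2) A family of conditions p_y∈B_{ν_y}, with ν_y∈M, is *M-independent* if each finite subfamily is M-complete for the corresponding product.

**2.10 Observation.** Independence is preserved by the following operations, applied to any number of members p:

- (a) strengthening p;
- (b) splitting p into |M∩λ| conditions of the same type;
- (c) restricting p to a higher type belonging to M;
- (d) for r∈M of the same type, replacing p by the condition r∗p ≤ r defined below.

*Proof.* Clauses (a) and (c) are clear. For (b), Gödel pairing gives B_ν ≅ B_ν^λ; take the components indexed by M∩λ.

For (d), at a common coordinate w put

(r∗p)(w) = r(w) ∪ (p(w)∖(max r(w)+1)).

Elsewhere use whichever thread is defined. The map p ↦ r∗p belongs to M and preserves order. If s ≤ r∗p, append to each thread of p the points which s adds to r∗p, starting a new thread where necessary. This gives p′ ≤ p with r∗p′ = s. So the map is a projection onto the cone below r, and projections belonging to M preserve completeness. □₂.₁₀

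## §3 A Jonsson cardinal of degree λ×ω

Let λ be a measurable limit of measurables in W. After forcing which adds no λ-sequences, we may assume 2^λ = λ⁺ and □_λ. Fix c as in 2.3, and an ultrapower embedding j : W → N by a normal measure on λ. We use the standard facts on Easton iterations and lifting embeddings in [Cu].

**3.1 The preparation.** For β<λ let κ_β be the first measurable above β. Recursively, call β a *stage* if it is strongly inaccessible and lies in no interval (β′,κ_{β′}] with β′ an earlier stage.

Let P be the Easton support iteration of length λ which at stage β uses the lottery sum [Ha] of all posets of size at most κ_β, up to isomorphism, that

- are <β-strategically closed,
- force |κ_β| ≤ 2^β, and
- add a pattern on β.

Such posets exist. Indeed, when β is reached it is still strongly inaccessible, and every smaller strongly inaccessible is an earlier stage. So every θ<β has a pattern by 2.2(3). Now apply 2.8 at β, with σ = 1 and h_0 the identity. This case needs no square sequence.

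Let G ⊆ P be generic. In W[G], λ is strongly inaccessible, 2^λ = λ⁺, and every θ<λ has a pattern.

Over W[G] we force with Q_{λ⁺}. Let h_0 be the identity. For 1 ≤ σ<λ⁺, bookkeeping supplies a Q_σ-name for an algebra 𝔄_σ on λ in a countable language, so that every such algebra in the final model is listed. We must define h_σ.

Fix σ and a generic g ⊆ Q_σ. Put W_σ = W[G][g] and N_σ = N[G][g]. Since |Q_σ| = λ, it belongs to N[G], and N_σ is closed under λ-sequences in W_σ. Let κ be the first measurable of N above λ. Fix in N_σ a normal measure 𝒰 on κ. The posets B_ν^κ are the same in N_σ and W_σ.

**3.2 Claim.** Let (1,0) ≤ ν∈Λ, and let t ⊆ B_ν^κ be generic over W_σ. In W_σ[t], j lifts to j : W_σ → N⁺ so that:

- (a) N⁺ is a generic extension of N_σ[t] with no new κ-sequences of ordinals;
- (b) every member of j(V_λ) is j(f)(λ) for some f : λ → V_λ in W_σ;
- (c) λ is regular in N⁺, and λ∈j(S_{ν′}) whenever ν<ν′∈Λ;
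- (d) there is an N⁺-generic H ⊆ j(B) in which any λ conditions have a lower bound.

*Proof.* In j(P) the ordinal λ is a stage, and by 2.8 we may choose Q_σ∗B_ν^κ there. By the λ⁺-c.c., N_σ[t] is closed under λ-sequences in W_σ[t]. The rest of j(P) is κ⁺-strategically closed in N_σ[t]. Counted in W_σ[t], it has at most |j(λ⁺)| = λ⁺ dense subsets from N_σ[t]. So we can build a generic for it and lift j to W[G].

Define q* of height λ, with ladder system L and support j[σ]. At coordinate j(k) put u_k∪{λ}, labelled by ρ_k and by ν+c(k,σ) at λ. We check that q*∈j(Q_σ).

- A tail of a thread of t through S_ν witnesses (R1) at λ, and (R2) is clear.
- Clause (Q2) is inherited from j[g].
- Clause (Q3) at λ follows from j(k)[λ] = j[k] and 2.3(a).

So q* is a lower bound for j[g].

By 2.8 and the same counting, there is a descending λ⁺-sequence below (q*,∅) generating a generic for j(Q_σ∗B). This gives the lift and (d). Clauses (a) and (b) are standard, and (c) follows from the labels of q*. □₃.₂

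Work in W_σ. Take sufficiently large regular χ₀ ≪ χ. Expand (H(χ),∈,<*) by constants for

- λ, 𝔄_σ, L, ⟨S_ν⟩, κ, 𝒰 and H(χ₀)^{N_σ};
- a sequence, indexed by ν, of names for j↾H(λ⁺) and H from 3.2.

Let Sk denote the Skolem hull. A *small model* is Sk(x) for some x∈[λ]^{<λ}. For a small M and I ⊆ κ put M⁻ = M∩H(χ₀)^{N_σ} and

M⁻(I) = {F(s) : n<ω, F∈M⁻, dom F = [κ]^n, s∈[I]^n} ≺ H(χ₀)^{N_σ}.

The next claim is a form of the higher-dimensional Δ-system argument; compare [Sh:276].

**3.3 Claim.** Let M be small and let μ<λ be infinite. There is I∈[κ]^μ such that:

- (a) M⁻(I)∩V_{λ+1} ⊆ M;
- (b) there are μ pairwise disjoint nonempty *blocks* in M⁻(I)∩[κ]^{≤λ}, such that every member of M⁻(I)∩[κ]^{≤λ} is covered by finitely many blocks.

*Proof.* Let K = Sk(λ). The set 𝒰∩K belongs to N_σ, so its intersection is in 𝒰. Take I of size μ inside this intersection. Since |V_{λ+1}|<κ in N_σ, Rowbottom's theorem gives (a).

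Write K = ⋃_{i<ω} K_i, where the K_i∈Sk(∅) increase, have size λ, and every set in K of size at most λ is included in some K_i. For this, enumerate the functions f∈Sk(∅) with domain λ^{<ω}. At step i add the range of the i-th function and the union of its values of size at most λ.

Call a function F : [κ]^n → κ from N_σ *reduced* if it is one-to-one on [X]^n for some X∈𝒰. We allow n = 0. The Erdős–Rado canonical theorem for normal measures says that each F : [κ]^n → κ in N_σ agrees, on some such [X]^n, with a reduced function of a fixed subtuple.

For s∈[I]^{<ω} let

Z_{s,i} = {F(s) : F∈K_i is reduced and has arity |s|}.

By the closure of N_σ, this set belongs to M⁻(I).

If s ≠ s′, then Z_{s,i}∩Z_{s′,i′} = ∅. [Why? Suppose F(s) = F′(s′), and say ι∈s∖s′. This equation has a homogeneous set in 𝒰∩K, which includes I. So it holds for all tuples arranged like s,s′ in some X∈𝒰. Varying only the position of ι contradicts that F is reduced.]

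The blocks are the nonempty sets Z_{s,i}∖⋃_{l<i} Z_{s,l}. There are exactly μ of them, since each ι∈I lies in some Z_{{ι},i}.

A nonempty member of M⁻(I)∩[κ]^{≤λ} has the form {F_ζ(s) : ζ<λ}, with ⟨F_ζ⟩∈M⁻. The reduced forms of the F_ζ all lie in one K_i, and the associated homogeneous sets can be taken in K. So this member is included in ⋃_{s′⊆s} Z_{s′,i}. □₃.₃

**3.4 Claim.** Assume that M is small and (1,0) ≤ ν∈Λ∩M. Let ⟨p_y : y∈Y⟩ be M-independent, with types ν_y ≥ ν. Assume ℵ₀ ≤ |Y|<λ and |{y : ν_y = ν}| = |Y|. Then there is a small M′ ⊋ M such that:

- (a) every member of M′∩λ∖M exceeds sup(M∩λ), and |M′| ≥ |Y|;
- (b) whenever ν_y>ν, some p′_y∈M′∩B_{ν_y} extends p_y;
- (c) B has an M′-complete condition.

*Proof.* Apply 3.3 with μ = |Y|. For each block Z, a bijection Z×λ → λ in M⁻(I) identifies the product of the copies of B_ν indexed by Z with B_ν.

Assign the conditions of type ν bijectively to the blocks. Assign the other p_y injectively to blocks Z_y, and on Z_y overwrite the coordinates with labels at least ν_y by p_y. The resulting conditions, one for each block, are M-independent. Together they form a condition p∈B_ν^κ.

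This p is M⁻(I)-complete. [Why? A maximal antichain in M⁻(I) has size at most λ, so it is supported on finitely many blocks. Under our identifications it becomes a maximal antichain in a finite power of B_ν. By 3.3(a) that antichain belongs to M, and independence applies.] All antichains of B_ν^κ in W_σ belong to N_σ, so p is also M-complete.

Force with B_ν^κ below p, getting t, and take j and H from the names in M. Then M[t] ≺ H(χ)[t] and M[t]∩W_σ = M. In N⁺ let R be the small model generated by (M∩λ)∪{λ}∪I. Since j(M) = j[M],

R = {j(f)(λ,s) : f∈M, s∈[I]^{<ω}}.

We show that R satisfies the image under j of the conclusion. This suffices by elementarity.

To represent a member of R∩j(V_{λ+1}) we can take f∈H(λ⁺), and then j(f)∈M[t]. Also, by 3.2(b) and elementarity of M[t],

(∗) M[t]∩j(V_λ) ⊆ R.

For (a), suppose j(f)(λ,s)<λ. Consider the function on [κ]^{|s|} sending s′ to j(f)(λ,s′) if this is an ordinal below λ, and to 0 otherwise. It belongs to M[t], and by 3.2(a) to N_σ[t]. Hence it has a name in M⁻. By completeness of p, its value at s lies in M⁻(I)∩λ = M∩λ. Thus R∩λ = M∩λ, while {λ}∪I ⊆ R.

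For (b), take the threads of t on Z_y with labels at least ν_y, and add λ to each. By 3.2(c) this is a condition in j(B_{ν_y}), and it extends p_y = j(p_y). It is defined from t, ν_y and the bijection for Z_y, which has the form Φ(s) with Φ∈M⁻ and s∈[I]^{<ω}. So the condition is F(s) for some F∈M[t]∩N_σ[t] of rank below j(λ). By (∗) it belongs to R.

For (c), let D = j(f)(λ,s)∈R be dense open in j(B). Intersect all dense open sets of the form j(f)(λ,s′), for s′∈[κ]^{|s|}. The intersection is dense by distributivity, and it belongs to M[t]∩N⁺. So it meets H inside M[t], hence inside R by (∗). Any lower bound for H∩R is therefore R-complete, and one exists by 3.2(d). □₃.₄

**3.5 Definition of h_σ.** There is a small M_0 such that M_0∩λ is an ordinal and B has an M_0-complete condition.

[Why? Force with B. As λ stays regular, for club many γ we have Sk(γ)∩λ = γ, and the generic meets each dense set of Sk(γ) inside Sk(γ). By distributivity, some condition extends all members of the generic lying in Sk(γ). Its completeness is a statement about W_σ.]

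Fix M_0 and such a condition. Say that a condition is *below x* if all ordinals occurring in it are at most x. Choose h_σ(x)<λ, greater than x, such that:

- M_0∩λ ⊆ h_σ(x), and the fixed M_0-complete condition is below h_σ(x);
- every instance of 3.4 with M∩λ ⊆ x, with |Y| ≤ 2^{|x|+ℵ₀}, and with all p_y below x, has a solution for which M′∩λ ⊆ h_σ(x) and the condition in (c) is below h_σ(x).

Up to reindexing there are fewer than λ such instances, so this is possible. The forcing is now fully defined.

**3.6 Claim.** In W_{σ+1}, the algebra 𝔄_σ has a proper subalgebra of size λ.

*Proof.* Write u, ρ, h for u_σ, ρ_σ, h_σ. Small models, S_ν and B_ν continue to refer to W_σ. Recall that W_{σ+1} has no new sequences of length less than λ.

Divide u∖{min u} into successive intervals a_ξ, for ξ<λ, putting consecutive points x<x′ together iff x′ ≤ h(x). By (Q2):

- for nonlimit ξ, a_ξ is a singleton;
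- for limit ξ, a_ξ consists of δ_ξ = sup ⋃_{ζ<ξ} a_ζ and at most one further point, whose label is at least ρ(δ_ξ);
- h(min u) < min a_0, and h(max a_ξ) < min a_{ξ+1}.

By (Q3):

(∗) if x∈u and lev ρ(x) ≤ n, then x∈S_{(n+1,0)}.

Starting from M_0, we build a continuous chain of small models M_ξ with M_ξ∩λ ⊆ min a_ξ. Each successor step will be an application of 3.4, with

|M_{ξ+1}| ≥ μ_ξ, where μ_ξ = |M_ξ|+2^{|ξ|}.

In particular μ_ξ = |M_ξ| for nonlimit ξ.

*The types.* For nonlimit ξ let ν_ξ = (1,0). For limit ξ, write ρ(δ_ξ) = (n,η). By (R2) and the growth of the models, η<otp(M_ξ∩λ). Let

ν_ξ = (n+1, the η-th member of M_ξ∩λ).

Then (1,0)<ν_ξ∈M_ξ, and δ_ξ∈S_{ν_ξ} by (∗). Since the models end-extend each other below λ, for limit ζ,ξ the inequality ρ(δ_ζ)<ρ(δ_ξ) implies ν_ζ<ν_ξ.

*The routes.* A *route to ξ* is a triple y = (E,ν,z) such that:

- E is a closed set of ordinals with maximum ξ, and z ⊆ ξ;
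- ν∈Λ∩M_{min E}, and ν>ν_ζ for all ζ∈E;
- for each ζ∈acc(E) of cofinality ω, all but finitely many points of L_{δ_ζ} lie in S_ν∩⋃_{ε∈E} a_ε.

A *terminal route* is defined in the same way, except that ξ∈acc(E), and ν = ν_ξ replaces ν>ν_ξ. In either case, for ζ∈E∩ξ, the triple y↾ζ = (E∩(ζ+1), ν, z∩ζ) is a route to ζ. There are at most μ_ξ routes to ξ.

For limit ξ there are 2^{|ξ|} terminal routes. [Why? Let e witness (R1) at δ_ξ, and put E = {ξ}∪{ζ : e∩a_ζ ≠ ∅}. Removing an initial segment of e, we have ν_ξ∈M_{min E}. For limit ζ∈E∩ξ we have ρ(δ_ζ)<ρ(δ_ξ), so ν_ζ<ν_ξ. The set e is coherent, and is included in S_{ν_ξ} by (∗). Thus (E,ν_ξ,z) is a terminal route for every z ⊆ ξ.]

*The recursion.* At step ξ we choose M_{ξ+1}, and conditions p_y, p′_y∈B_ν for each route y = (E,ν,z) to ξ, such that:

- (i) the family of these p_y is M_ξ-independent;
- (ii) every thread of p_y includes a_ξ∩S_ν;
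- (iii) p′_y∈M_{ξ+1}, p′_y ≤ p_y, and p_y ≤ p′_{y↾ζ} for all ζ∈E∩ξ.

*First*, suppose that ξ is a limit. Let y be a terminal route, or a route with ξ∈acc(E). Define p⁰_y by taking the coordinatewise union of the p′_{y↾ζ}, for ζ∈E∩ξ, and adding δ_ξ to each thread.

This is a condition. By (ii), each thread includes a_ζ∩S_ν for all large ζ∈E∩ξ. So if cf ξ = ω, it contains a tail of L_{δ_ξ}. Also δ_ξ∈S_{ν_ξ} ⊆ S_ν.

These conditions are M_ξ-independent. To see this, take finitely many distinct triples. Their sets E have a common part unbounded in ξ. If cf ξ>ω, this is because they are clubs. If cf ξ = ω, it is because each contains the indices of the intervals meeting a tail of the single ladder L_{δ_ξ}. Given a dense set in M_ξ, choose a common ζ so large that the dense set belongs to M_ζ and the restricted triples are distinct. Now use (i) at ζ.

*Second*, we obtain μ_ξ spare conditions of type ν_ξ by 2.10(b). If ξ is a limit, split the conditions of the terminal routes. If not, split the M_ξ-complete condition supplied by 3.5. Together with the p⁰_y for routes, they form an M_ξ-independent family.

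*Third*, assign a different spare to each route with ξ∉acc(E), leaving μ_ξ spares unused. Restrict it to the type ν of the route. If E∩ξ ≠ ∅, apply 2.10(d) with r = p′_{y↾max(E∩ξ)}, which belongs to M_ξ. Call the result p⁰_y.

All conditions obtained so far are below min a_ξ. For each route y to ξ, form p_y by adding a_ξ∩S_ν to every thread of p⁰_y. By 2.10, these conditions and the unused spares are M_ξ-independent.

*Finally*, apply 3.4 to this family, with ν_ξ in the role of ν. The family has size μ_ξ ≤ 2^{|max a_ξ|} and lies below max a_ξ. By the choice of h we get M_{ξ+1}, the p′_y, and an M_{ξ+1}-complete condition, with M_{ξ+1}∩λ and this condition bounded below min a_{ξ+1}. This completes step ξ.

The set λ∩⋃_{ξ<λ} M_ξ is a subalgebra of 𝔄_σ of size λ. By 3.4(a), it omits the ordinal M_0∩λ. □₃.₆

*Proof of 1.2.* Force with P∗Q_{λ⁺}. By 2.8, λ remains strongly inaccessible. By the λ⁺-c.c. and the bookkeeping, every algebra on λ is some 𝔄_σ. So λ is Jonsson by 3.6.

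The ranked club u_0 and 2.2(1) give rk(λ) ≤ λ×ω. Shelah's theorem gives the reverse inequality. Every strongly inaccessible β<λ has a pattern, so rk(β)<β×ω. □₁.₂

The construction does not control the weakly inaccessible cardinals in the intervals (β,κ_β]. The following are left open.

**3.7 Question.**

1) Can the first *weakly* inaccessible λ with rk(λ) ≥ λ×ω be Jonsson?

2) By 1.2, hypotheses (a) and (b) of 1.1 cannot both be dropped. Does either one alone suffice?

## References

- [Ah] S. Ahmed, *Reflecting on inaccessible Jónsson cardinals*, arXiv:1901.02417.
- [Cu] J. Cummings, *Iterated forcing and elementary embeddings*, in Handbook of Set Theory, Springer, 2010.
- [Ha] J. D. Hamkins, *The lottery preparation*, Ann. Pure Appl. Logic 101 (2000).
- [Ku] K. Kunen, *Saturated ideals*, J. Symbolic Logic 43 (1978).
- [Sh:276] S. Shelah, *Was Sierpiński right? I*, Israel J. Math. 62 (1988).
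- [Sh:365], [Sh:380] S. Shelah, Chapters III and IV of *Cardinal Arithmetic*, Oxford University Press, 1994.
- [Sh:413] S. Shelah, *More Jonsson algebras*, Arch. Math. Logic 42 (2003). Numbering follows arXiv:math/9809199.
- [Sh:666] S. Shelah, *On what I do not understand (and have something to say): Part I*, arXiv:math/9906113.
- [To] S. Todorčević, *Walks on Ordinals and Their Characteristics*, Birkhäuser, 2007.
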